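\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cC}{\mathcal C}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[The Ramanujan zeta function and Mahler measures]{The Ramanujan zeta function and Mahler measures of integer polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rogers wrote $L(\Delta,k)$ as an explicit period for $k\ge12$, and suggested that $L(\Delta,12)/\pi^{12}$ might be related to the Mahler measure of a polynomial in twelve variables. We prove that for every $k\ge12$, a positive integer multiple of $L(\Delta,k)/\pi^{2k-12}$ is the Mahler measure of a polynomial in $2k-12$ variables with integer coefficients. The method applies to every positive regulator period of a Milnor symbol. In particular it treats $L'(f,0)$ for all newforms $f$ with rational coefficients.
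\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and previous results}
Let $\Delta=q\prod_{n\ge1}(1-q^n)^{24}$ be the cusp form of weight $12$, and let $L(\Delta,s)$ be its $L$-series. Work of Beilinson \cite{Be} and of Deninger and Scholl \cite{DS} relates the non-critical values of modular $L$-series to periods in the sense of Kontsevich and Zagier \cite{KZ}. Rogers \cite{Ro} made this explicit for $\Delta$. He expressed $L(\Delta,k)$, for each $k\ge12$, as a double integral of Eisenstein series, and deduced that it is a period.

Mahler measures give periods of a very special shape. If $P$ is a nonzero Laurent polynomial in $n$ variables, its Mahler measure $m(P)$ is the mean of $\log|P|$ over the unit torus $\T^n$. When $P$ has integer coefficients, $\pi^nm(P)$ is a period. In the last section of \cite{Ro}, Rogers proposed that $L(\Delta,12)/\pi^{12}$ might be related to the Mahler measure of a polynomial in $12$ variables.

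Deninger \cite{De} interpreted Mahler measures as regulators, and Boyd \cite{Bo} found many numerical identities with $L$-values of elliptic curves. Identities have been proved for particular forms of small weight; see \cite{RZ}, \cite{BN}, \cite{PRS}, and the account of the recent work of Brunault and Wang in \cite{Zh}. The closest general results concern Dirichlet series. For an odd quadratic character $\chi$, Guo and Tao showed that a nonzero rational multiple of $L'(\chi,1-2k)$ is the measure of a rational function in $2k$ variables \cite{GT1}, and of an integer polynomial if $k\ge2$ \cite{GT2}. Integrality is a real restriction. Measures of integer polynomials can be added, but there is no evident way to subtract them, and clearing a denominator adds an unwanted logarithm.

\subsection{Main results}
The case $k=12$ of our first theorem gives the relation that Rogers proposed.

\begin{theorem}\label{thm:delta}
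Let $k\ge12$ be an integer, and put $n=2k-12$. There exist a positive integer $N$ and a polynomial $P\in\Z[x_1,\dots,x_n]$, without zeros on $\T^n$, such that
\begin{equation*}
m(P)=N\,\frac{L(\Delta,k)}{\pi^{2k-12}}.
\end{equation*}
\end{theorem}

By the functional equation, the right-hand side is a nonzero rational multiple of $L'(\Delta,12-k)$. At the first non-critical point we can allow any weight and level.

\begin{theorem}\label{thm:newform}
Let $f$ be a newform of weight $w\ge2$ with rational coefficients. There exist an integer $N\ne0$ and a polynomial $P\in\Z[x_1,\dots,x_w]$ such that $m(P)=NL'(f,0)$. In particular, for every elliptic curve $E/\Q$, a nonzero integer multiple of $L'(E,0)$ is the Mahler measure of a polynomial in $\Z[x,y]$.
\end{theorem}

Both theorems come from a converse to Deninger's formula. Let $g=(g_0,\dots,g_d)$ be a tuple of zero-free holomorphic functions. Write $\log g_j=2\pi(\lambda_j+i\theta_j)$, and set
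\begin{equation}\label{eta}
\omega(g):=\bigwedge_{j=0}^d\frac{\d\log g_j}{2\pi i},\qquad
\eta(g):=\sum_{j=0}^d(-1)^j\log|g_j|\,\Re\int_0^1\bigwedge_{l\ne j}(\d\theta_l-it\,\d\lambda_l)\,\d t.
\end{equation}
Here $t$ is a scalar parameter. Up to normalization, $\eta$ is the usual regulator form. It is multilinear in the $g_j$, and $\d\eta=-2\pi\Im\omega$. Thus $\eta$ is closed on a complex manifold of dimension $d$. A \emph{regulator period of weight $d+1$} is a number $\int_\gamma\eta(g)$, where the $g_j$ are units on a smooth affine variety $X/\Qb$ of dimension $d$, and $\gamma\in H_d(X(\C),\Q)$. Let $\mathcal R_n$ be the $\Q$-span of the regulator periods of weight $n$.

\begin{theorem}\label{thm:reg}
Let $n\ge2$, and let $t\in\mathcal R_n$ be positive. Then $Nt=m(P)$ for a positive integer $N$ and a polynomial $P\in\Z[x_1,\dots,x_n]$ without zeros on $\T^n$.
\end{theorem}

In Section \ref{sec:L} we show that the $L$-values lie in $\mathcal R_n$. Section \ref{sec:torus} turns regulator periods into integrals over a torus, and Section \ref{sec:int} produces the integer polynomials. These are existence proofs, and we do not exhibit $P$.

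\section{Regulator formulas for $L(\Delta,k)$ when $k\ge12$}\label{sec:L}

\begin{proposition}\label{prop:delta}
If $k\ge12$, then $L(\Delta,k)/\pi^{2k-12}\in\mathcal R_{2k-12}$.
\end{proposition}

The ingredients are known. We use Beilinson's Eisenstein symbols \cite{Be} and their products \cite{DS}, and we integrate along the imaginary axis as Brunault does in \cite{Br}. We give the details because we need actual units and a compact cycle.

Let $E_\kappa$ be the Eisenstein series of even weight $\kappa$ with constant term $1$, and put
\begin{align*}
R_\kappa(\tau)&:=E_\kappa(\tau)-2^\kappa E_\kappa(2\tau),\\
S_\kappa(\tau)&:=E_\kappa(\tau/2)-(1+2^{\kappa-1})E_\kappa(\tau)+2^{\kappa-1}E_\kappa(2\tau).
\end{align*}
The series $R_\kappa$ ($\kappa\ge4$) has period $1$ and vanishes at the cusp $0$. The series $S_\kappa$ ($\kappa\ge2$) contains only odd powers of $e^{\pi i\tau}$. Both are modular on $\Gamma(2)$. Set $j=k-12$, and define even integers
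\[
(a,b):=\begin{cases}(j+10,\,j)&\text{if $k$ is even},\\ (j+5,\,j+5)&\text{if $k$ is odd}.\end{cases}
\]
Rogers's formulas \cite[Theorem 2]{Ro} say that $L(\Delta,k)/\pi^{2k-11}$ is a rational multiple of
\begin{equation*}
\int_0^\infty\!\!\int_u^\infty(z-u)^ju^5z^{b-j}R_{a+2}(2iu)S_{b+2}(2iz)\,\d z\,\d u.
\end{equation*}
For even $k$ this is his integral. For odd $k$ it follows from his integral by the substitution $(u,z)\mapsto(1/(4z),1/(4u))$ and the relation $E_\kappa(i/u)=(iu)^\kappa E_\kappa(iu)$. Now let
\[
v_0(\tau,\tau'):=(\tau'-\tau)^j\tau^5\tau'^{\,b-j},\qquad
\mathcal J:=\int_0^{i\infty}\!\!\int_\tau^{i\infty}v_0(\tau,\tau')R_{a+2}(\tau)S_{b+2}(\tau')\,\d\tau'\,\d\tau.
\]
Since $v_0$ is homogeneous of odd degree, $\mathcal J$ is purely imaginary. We have $a+b+2=2k-12$, so we must prove that $\pi\Im\mathcal J\in\mathcal R_{a+b+2}$.

Let $\Gamma=\Gamma(4)$, and let $\mathcal E$ be the universal elliptic curve over $Y=\Gamma\backslash\mathbb H$. Both are defined over $\Qb$. For even $a\ge2$, let $U_a\to Y$ be the smooth affine variety whose fibre is
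\[
U_{a,\tau}=\{(P_0,\dots,P_a)\in\mathcal E_\tau^{a+1}:\ P_0+\dots+P_a=0,\ 2P_i\neq0\text{ for all }i\}.
\]
Put $U_0=Y$. Let $V_a$ be the space of polynomials in $\Q[\tau]$ of degree at most $a$. A matrix $g\in\mathrm{SL}_2(\Z)$ with bottom row $(c,d)$ acts on $V_a$ by $(gv)(g\tau)=(c\tau+d)^{-a}v(\tau)$.

\begin{lemma}\label{lem:eis}
Let $a\ge2$ be even, and let $E$ be $R_{a+2}$ or $S_{a+2}$. There are a $\Gamma$-equivariant linear map $v\mapsto[v]$ from $V_a$ to $H_a(U_{a,\tau},\Q)$, and a rational combination $\xi$ of $(a+1)$-tuples of units on $U_a$, such that
\[
\int_{[v]}\omega(\xi)=v(\tau)E(\tau)\,\d\tau.
\]
The same holds for $a=0$ and $E=S_2$, with a unit that tends to $1$ at $i\infty$.
\end{lemma}

\begin{proof}
For $a=0$, take three times the modular unit $\prod_{r\text{ odd}}\bigl((1-e^{\pi ir\tau})/(1+e^{\pi ir\tau})\bigr)^8$, in the sense of formal linear combinations.

Now let $a\ge2$. The coordinates $z=x+y\tau$ identify $U_{a,\tau}$ with the complement of a fixed set $D$ in $\Theta=(\R^2/\Z^2)^a$. For a primitive vector $\ell\in\Z+\Z\tau$, consider the subtorus $\{(t_1\ell,\dots,t_a\ell)\}$ of $\Theta$. Almost all of its translates avoid $D$. Their classes in $H_a(U_{a,\tau})$ are constant on finitely many chambers of rational volume. Let $[\ell^a]$ be the average of these classes.

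Taking preimages under multiplication by $3$ defines an operator on $H_a(U_{a,\tau},\Q)$, and $[\ell^a]$ has eigenvalue $3^a$. The kernel of $H_a(U_{a,\tau})\to H_a(\Theta)$ is a quotient of $H_{a+1}(\Theta,U_{a,\tau})\cong H^{a-1}(D)$, where the operator acts by pullback. The components of $D$ and their intersections are translates of subtori by $2$-torsion points. By Mayer--Vietoris, the eigenvalues on $H^{a-1}(D)$ are powers $3^i$ with $i<a$. Hence the classes $[\ell^a]$ satisfy all linear relations among their images $\ell^{\otimes a}$ in $H_a(\Theta)$. The polynomials $\ell^a$ span $V_a$, so we obtain the equivariant map $v\mapsto[v]$.

Let each of $f_0,\dots,f_a$ be a function on $\mathcal E$ with divisor $2(P)-2(0)$ for some section $P$ of order two. Write
\[
\frac{\d\log f_i}{2\pi i}=A_i\,(\d x+\tau\,\d y)+B_i\,\d\tau.
\]
On each fibre $A_i$ is integrable and $B_i$ is bounded. The derivative of this current is the divisor of $f_i$. Compare the coefficients of $e^{2\pi i(px+qy)}$, and put $\lambda=2\pi i(p\tau-q)$. We find that $\lambda\widehat A_i=c_i$ and $\widehat A_i=-\lambda\widehat B_i$. Here $c_i$ is $2((-1)^p-1)$, $2((-1)^q-1)$ or $2((-1)^{p+q}-1)$, according to the section. For $\xi=(f_0(P_0),\dots,f_a(P_a))$ we have
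\[
\omega(\xi)=\sum_{i=0}^aB_i(P_i)\prod_{l\ne i}A_l(P_l)\ \d\tau\wedge\bigwedge_{l=1}^a(\d x_l+\tau\,\d y_l).
\]
The mean of each summand over $\Theta$ is the value at $0$ of a continuous convolution, whose Fourier series converges absolutely. Therefore
\[
\int_{[\ell^a]}\omega(\xi)=-(a+1)\,\ell^a\sum_{(p,q)\ne(0,0)}\frac{c_0c_1\cdots c_a}{\lambda^{a+2}}\ \d\tau.
\]
If exactly two of the three sections are used, then $c_0\cdots c_a$ is supported on a single nonzero class of $(p,q)$ modulo $2$, where it is constant. The rational span of the three resulting series contains $E_{a+2}(\tau/2)$, $E_{a+2}(\tau)$ and $E_{a+2}(2\tau)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:delta}]
Choose $\xi$ on $U_a$ for $R_{a+2}$, and $\xi'$ on $U_b$ for $S_{b+2}$. For $v\in V_a$ and $v'\in V_b$, put
\[
\phi(v)=vR_{a+2}\,\d\tau,\quad \phi'(v')=v'S_{b+2}\,\d\tau,\quad
H(v)=\int_{[v]}\eta(\xi),\quad H'(v')=\int_{[v']}\eta(\xi').
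\]
The functions $H$ and $H'$ on $\mathbb H$ are $\Gamma$-equivariant, and they satisfy $\d H=-2\pi\Im\phi$ and $\d H'=-2\pi\Im\phi'$. These properties determine $H$, and also $H'$ if $b>0$, because $V_a$ and $V_b$ then have no invariant functionals. The translation $T:\tau\mapsto\tau+1$ normalizes $\Gamma$. It follows that $H$ is invariant under $T$, and $H'$ changes sign. We claim that
\begin{align}
H'(v')&=2\pi\Im\psi(v'),\quad\text{where }\psi(v'):=\int_\tau^{i\infty}\phi'(v'),\label{Hinf}\\
H(v)&=-2\pi\Im\int_0^\tau\phi(v)\quad\text{if }v(0)=0.\label{Hzero}
\end{align}
In each case the difference of the two sides is a functional independent of $\tau$. In \eqref{Hinf} it vanishes on $(1+T)V_b=V_b$; when $b=0$ we use the normalization of the unit instead. In \eqref{Hzero} it is invariant under $\sigma=\left(\begin{smallmatrix}1&0\\4&1\end{smallmatrix}\right)$, so it vanishes on $(1-\sigma)V_a=\{v:v(0)=0\}$.

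The variety $X=U_a\times_YU_b$ has dimension $a+b+1$. On it, $\eta(\xi,\xi')$ differs by an exact form from
\begin{equation}\label{cup}
\eta(\xi)\wedge\Re\omega(\xi')-\Re\omega(\xi)\wedge\eta(\xi').
\end{equation}
Indeed, for single tuples both forms are pulled back from $(\C^\times)^{a+b+2}$, where they have the same derivative and vanish on the unit torus. Integrating \eqref{cup} over $[v]\times[v']$ gives the closed $1$-form
\[
\Xi(v\otimes v'):=H(v)\Re\phi'(v')-H'(v')\Re\phi(v).
\]
A $1$-cycle on $Y$ with coefficients in $V_a\otimes V_b$ sweeps out a chain on $X$, which can be closed by chains inside finitely many fibres. The form \eqref{cup} vanishes on fibres. Hence every period of $\Xi$ belongs to $\mathcal R_{a+b+2}$.

Consider the chain $[0,i\infty]\otimes v_0-[1,i\infty]\otimes Tv_0$. We truncate it near the cusps and close it by horocyclic arcs. At $i\infty$ this is possible because $(1-T)v_0$ lies in the image of $1-T^4$. By \eqref{Hinf}, $\Xi$ decays exponentially there.

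At $0$ we need $v_0=(1-\sigma)v_1$. The inversion $\tau\mapsto-1/\tau$ takes $v_0$ to $\pm(\tau'-\tau)^j\tau^{a-j-5}$, and turns $\sigma$ into a translation. In these coordinates we can take $v_1=(\tau'-\tau)^jp(\tau)$ with $\deg p=a-j-4$. Its degree in $\tau$ is less than $a$, so in the original coordinates $v_1$ is divisible by $\tau$. By \eqref{Hzero}, $\Xi(v_1)$ decays exponentially at $0$. The cusp $1$ is treated by applying $T$.

Since $T$ changes the sign of $\Xi$, the period of the closed chain is $2\int_0^{i\infty}\Xi(v_0)$. Finally, \eqref{Hinf} gives $\Xi=-\d(H\Re\psi)-2\pi\Im(\phi\,\psi)$. As $\tau$ divides $v_0$, the boundary terms vanish. The period is therefore $-4\pi\Im\mathcal J$.
\end{proof}

\begin{proposition}\label{prop:newform}
If $f$ is a newform of weight $w\ge2$ with rational coefficients, then $L'(f,0)\in\mathcal R_w$.
\end{proposition}

\begin{proof}
Let $d=w-1$, and let $X$ be the smooth projective modular curve or Kuga--Sato variety of dimension $d$ attached to $f$. The form $f$ cuts out a direct summand $M_f$ of the Hodge structure $H^d(X(\C),\Q)$, of type $(d,0),(0,d)$ \cite{Sc}. We use the following theorem of Beilinson \cite{Be} for $w=2$, and of Deninger--Scholl \cite{DS} and Gealy \cite{Ge} in general; see also \cite[\S1]{Br}. There is a class $\xi\in H^w_{\mathcal M}(X,\Q(w))$ whose regulator in $H^d(X(\C),(2\pi i)^d\R)$ has $M_f$-component $(2\pi i)^dL'(f,0)\delta$, with $0\ne\delta\in M_f$.

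Motivic cohomology of a field in bidegree $(w,w)$ is Milnor $K$-theory \cite{To}. So on a dense affine open set $U$, the class $\xi$ is a rational combination of symbols of units, and its regulator is represented by $\pm(2\pi i)^d\eta(\xi)$. The kernel of $H^d(X)\to H^d(U)$ has no part of type $(d,0)$ or $(0,d)$, so it projects to zero in $M_f$. Every rational functional on $M_f$, composed with this projection, therefore comes from a class $\gamma\in H_d(U(\C),\Q)$. Choose one that takes the value $1$ on $\delta$.
\end{proof}

The number $L(\Delta,k)$ is positive by the Euler product, and $L'(f,0)\neq0$ by the Euler product and the functional equation. Thus Theorems \ref{thm:delta} and \ref{thm:newform} follow from Theorem \ref{thm:reg}. The statement on elliptic curves uses the modularity theorem.

\section{From regulators to integrals over a torus}\label{sec:torus}

A \emph{Nash unit} on $\T^d$ is a function $g$ that is holomorphic and zero-free near $\T^d$, and algebraic over $\Q(x_1,\dots,x_d)$. For $d=0$ it is a nonzero algebraic number. Let $I(g)$ be the mean of $\log|g|$ over $\T^d$, and let $W_d$ be the $\Q$-span of these means. Let $W_{-1}$ be the $\Q$-span of the logarithms of the positive integers. Then $W_{d-1}\subseteq W_d$.

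We will twice use the following fact.
\begin{itemize}
\item[($*$)] If $K\subset\T^d\times\C^r$ is compact and has finite fibres over $\T^d$, then polynomials in $x_1^{\pm1},\dots,x_d^{\pm1},w_1,\dots,w_r$ are uniformly dense in the continuous functions on $K$.
\end{itemize}
To see this, interpolate on each fibre, glue with a partition of unity on $\T^d$, and approximate the partition by Laurent polynomials.

\begin{proposition}\label{prop:torus}
If $d\ge1$, then $\mathcal R_{d+1}\subseteq W_d$.
\end{proposition}

\begin{proof}
Consider $\int_\gamma\eta(g)$ on a connected variety $X$, which we identify with $X(\C)$. We first replace $\gamma$ by a branched cover of $\T^d$.

\emph{Step 1: a continuous cover.} Let $\xi\in H^d(X,\R)$ be the class of $\eta(g)$. Let $\xi_r$ be the class on the symmetric power $\Sym^rX$ whose pullback to $X^r$ is $\sum_i\mathrm{pr}_i^*\xi$. Choose a base point, and let $JX$ be James's free monoid on $X$ with the base point as identity \cite{Ja}. The $\xi_r$ define a class on $JX$. It is additive with respect to the multiplication, so it vanishes on products of homology classes of positive degree.

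The rational homology algebra of a connected topological monoid is generated by spherical classes \cite[Appendix]{MM}. Thus a positive multiple $N\gamma$ is spherical in $JX$, modulo products. Compose with a map $\T^d\to S^d$ of degree one. We obtain a continuous family of words $p_1\cdots p_r$, indexed by $x\in\T^d$, for which the pullback of $\xi_r$ has integral $N\int_\gamma\eta(g)$.

We place the letters in the plane, as in the labelled configurations of \cite{Se}. Choose a continuous $h:X\to[0,1]$ that vanishes at the base point and equals $1$ outside a small ball around it. Choose $c:X\to X$, homotopic to the identity, that collapses the ball to the base point. Put
\[
w_j=h(p_j)\bigl(h(p_1)+\dots+h(p_j)+i(1-h(p_j))\bigr).
\]
The unordered family of pairs $(w_j,c(p_j))$ does not depend on where the identity letters are inserted, and it is continuous in $x$. Two of the $w_j$ can coincide only if both letters lie in the ball. Let $F_0(x,w)=\prod_j(w-w_j)$, and let $K_0\subset\T^d\times\C$ be its zero set. Then $\varphi_0(x,w_j)=c(p_j)$ defines a continuous map $K_0\to X$.

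\emph{Step 2: an algebraic cover.} Embed $X$ in an affine space, and choose an algebraic complement over $\Qb$ to its tangent bundle. The addition map on this complement is \'etale along the zero section. Its inverse gives a holomorphic retraction $\rho$ onto $X$ near $\varphi_0(K_0)$, which is algebraic over $\Qb$. By ($*$), approximate $\varphi_0$ by a polynomial map $\psi$ over $\Q(i)$. Then $\varphi=\rho\circ\psi$ is holomorphic and algebraic on a neighbourhood $\Omega$ of $K_0$ in $(\C^\times)^d\times\C$.

Approximate $F_0$ by a polynomial $F$ over $\Q(i)[x_1^{\pm1},\dots,x_d^{\pm1}]$, monic of degree $r$ in $w$. After adding a small constant and rescaling the $x_j$ by rationals near $1$, we may assume that $V=\{F=0\}$ is smooth and that $0$ is a regular value of $(\log|x_j|)_j$ on $V$. The fibre $K\subset\Omega$ over $0$ is a closed manifold, oriented so that $K\to\T^d$ preserves orientation where it is unramified. The map sending $x$ to $\{\varphi(x,w):F(x,w)=0\}\in\Sym^rX$ is homotopic to the one in Step 1. Pulling back to the space of ordered roots, we see that the integral of $\xi_r$ over this map is the integral of $\varphi^*\xi$ over $K$. With $f_j=g_j\circ\varphi$, this gives
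\[
\int_K\eta(f_0,\dots,f_d)=N\int_\gamma\eta(g).
\]

\emph{Step 3: changes of coordinates.} Choose $\delta>0$ so that the compact set $V_\delta\subset V$, on which all $\bigl|\log|x_j|\bigr|\le\delta$, lies in $\Omega$. Fix $e\in\{0,1\}^d$, and put $z_j=x_j^Mf_j^{e_j}$ for $1\le j\le d$. For large $M$, the maps
\[
L_t=\bigl(M\log|x_j|+te_j\log|f_j|\bigr)_{j=1}^d,\qquad0\le t\le1,
\]
stay away from $0$ on the boundary of $V_\delta$. So the map $z$, on the interior of $V_\delta$, is proper over a neighbourhood of $\T^d$. Its fibres there are compact analytic subsets of affine space, and hence finite. The product $G_e$ of the values of $f_0$ on a fibre, counted with multiplicity, is therefore a Nash unit.

If $v$ is a small regular value of $L_1$, then $L_1^{-1}(v)$ is homologous to $K$. By \eqref{eta}, the integral of $\eta(f_0,z_1,\dots,z_d)$ over $L_1^{-1}(v)$ is the mean of $\log|G_e|$ over the torus $|z_j|=\exp v_j$, plus a fixed linear form in $v$. Letting $v\to0$, we get $\int_K\eta(f_0,z_1,\dots,z_d)=I(G_e)$. By multilinearity,
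\[
\int_K\eta(f_0,\dots,f_d)=\sum_e(-1)^{d-e_1-\dots-e_d}I(G_e)\in W_d.\qedhere
\]
\end{proof}

\section{Polynomials with integer coefficients}\label{sec:int}

By Proposition \ref{prop:torus}, the following result implies Theorem \ref{thm:reg}.

\begin{theorem}\label{thm:nash}
Let $n\ge2$, and let $t\in W_{n-1}$ be positive. Then $Nt=m(P)$ for a positive integer $N$ and a polynomial $P\in\Z[x_1,\dots,x_n]$ without zeros on $\T^n$.
\end{theorem}

Fix $n$, and write $A_d=\Z[x_1^{\pm1},\dots,x_d^{\pm1}]$. Let $\cC\subset[0,\infty)$ be the set of numbers $m(P)/N$, where $N\ge1$ and $P\in A_n$ has no zeros on $\T^n$. It is closed under sums and nonnegative rational multiples. For real $t$, put
\[
\|t\|:=\inf\{c\log2:\ c\in\Q_{>0},\ c\log2+t\in\cC,\ c\log2-t\in\cC\}\in[0,\infty].
\]
This function is subadditive and homogeneous over $\Q$, and $\|t\|\ge|t|$. Moreover,
\begin{equation}\label{two}
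t+u\in\cC\ \text{ and }\ -t+u'\in\cC\quad\Longrightarrow\quad\|t\|\le\max(\|u\|,\|u'\|).
\end{equation}
Call $t$ \emph{good} if $\inf_{c\in\Q}\|t-c\log2\|=0$. The good numbers form a $\Q$-vector space that is closed for $\|\cdot\|$, and on which $\|t\|=|t|$. A positive good number $t$ belongs to $\cC$, since we can choose $c$ with $\|t-c\log2\|<c\log2$. It therefore suffices to prove that all elements of $W_{n-1}$ are good.

Guo and Tao also obtain positivity by comparison with a fixed order unit \cite[\S3]{GT2}, and they isolate one conjugate in Jensen's formula in \cite[\S2]{GT1}. The new step here is Lemma \ref{lem:main}.

We note one consequence of Jensen's formula. If $d\ge1$, and $P$ is a Laurent polynomial over $\Qb$ without zeros on $\T^d$, then
\begin{equation}\label{lower}
m(P)\in W_{d-1}.
\end{equation}
Indeed, regard $P$ as a polynomial in $x_d$. Its leading coefficient, times the product of its roots outside the unit circle, is a Nash unit $g$ on $\T^{d-1}$, and $m(P)=I(g)$.

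Call a Nash unit $G$ \emph{dominant} if it is a root of a monic polynomial over $A_d$ whose roots $G=G_1,G_2,\dots,G_\nu$ satisfy $|G_\sigma|<|G|$ on $\T^d$ for $\sigma\ge2$. The inequalities persist on a closed polyannulus $\mathcal A$ around $\T^d$. The traces $a_N=\sum_\sigma G_\sigma^N$ lie in $A_d$, and uniformly on $\mathcal A$ we have
\begin{equation}\label{flat}
G^N/a_N\to1,\qquad G_\sigma^N/a_N\to0\quad(\sigma\ge2).
\end{equation}
If $F$ is a polynomial in $G$ over $A_d$, we write $F_\sigma$ for the result of replacing $G$ by $G_\sigma$.

\begin{lemma}\label{lem:dom}
For $d\ge0$, the space $W_d$ is spanned by the numbers $I(G)$ with $G$ dominant.
\end{lemma}

\begin{proof}
Let $g$ be a Nash unit. Replacing $g(x)$ by $g(x)\overline{g(\bar x)}$ doubles $I(g)$, so we may assume that $g(\bar x)=\overline{g(x)}$. Following \cite{AM}, let $\mathcal O$ be the integral closure of $A_d\otimes\Q$ in $\Q(x,g)$. It is the coordinate ring of a normal variety, finite over $(\C^\times)^d$. Let $K$ be the preimage of $\T^d$ in this variety.

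The elements of $\mathcal O$ are holomorphic near $\T^d$, so they define a holomorphic section. A normal variety is locally irreducible, so the section has open image. Thus the image $K_1$ of $\T^d$ is open and closed in $K$, and the cover has local degree one along $K_1$. The set $K_1$ is stable under complex conjugation. By ($*$), every continuous function on $K$ that commutes with conjugation is a uniform limit of elements of $\mathcal O$. Choose $E\in\mathcal O$ within $1/3$ of the indicator function of $K_1$.

Since $g$ is regular on $K_1$, generators $b_i$ of the ideal $\{b\in\mathcal O:bg\in\mathcal O\}$ have no common zero there. Approximating the functions $\overline{b_i}$ in $\sum\overline{b_i}b_i$, we obtain an element $b$ of the ideal without zeros on $K_1$. For large $p$ and a suitable integer $c$, both $cbgE^p$ and $cbE^p$ are dominant. Their quotient is $g$.
\end{proof}

\begin{lemma}\label{lem:const}
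We have $\|\log b\|\le7\log b$ for every positive integer $b$, and $\|t\|<\infty$ for every $t\in W_0$.
\end{lemma}

\begin{proof}
Let $\epsilon=2^{-10}$. For $|z|\le1$, the equation $s^2(s-1)=\epsilon z$ has two roots with $|s|<1/16$, and one root $s_0(z)$ with $|s_0-1|<2\epsilon$. On $|z|=1$ we have $|s_0-1|>\epsilon/2$. Put $\Phi(s,r)=2^{14}s^4r(s-r)$. If $r$ is close to $1$, the only zero of $s_0(z)-r$ in the disc is $z=r^2(r-1)/\epsilon$. As $s_0(0)=1$, Jensen's formula shows that the mean of $\log|\Phi(s_0(z),r)|$ on $|z|=1$ is $4\log2-\log|r|$.

Let $\beta_1,\dots,\beta_\nu$ be the roots of a monic integer polynomial. Suppose that $a\in\Z$, that $\beta_1/a$ is close to $1$, and that the other $\beta_\sigma/a$ are close to $0$. Then
\[
2^{50\nu}\prod_{s^2(s-1)=\epsilon z}\ \prod_{\sigma=1}^\nu a^2\bigl(y-\Phi(s,\beta_\sigma/a)\bigr)\in\Z[y,z].
\]
On $|z|=1$ we have $|\Phi|>1$ when $s=s_0$ and $\sigma=1$, and $|\Phi|<1$ in all other cases. Hence
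\[
(6\nu+1)\log|a|+(50\nu+4)\log2-\log|\beta_1|\in\cC.
\]
Take $\nu=1$, $\beta_1=b^N$ and $a=2^i$, along a sequence with $N\to\infty$ and $b^N/2^i\to1$. Since $\log b\in\cC$, this proves the first assertion.

Next let $G$ be a dominant algebraic number, and take $\beta_\sigma=G_\sigma^N$ and $a=a_N$ with $N$ large. We find that $-N\log|G|+u'\in\cC$ for some $u'\in W_{-1}$. The polynomial $\prod_\sigma(ay-2\beta_\sigma)$ shows that $N\log|G|+u\in\cC$ for some $u\in W_{-1}$. Now apply \eqref{two} and Lemma \ref{lem:dom}.
\end{proof}

In the next two lemmas, $0\le d\le n-1$ and $G$ is dominant on $\T^d$. If $d\ge1$, we assume that every element of $W_{d-1}$ is good. By \eqref{lower} or Lemma \ref{lem:const}, we then have
\begin{equation}\label{seven}
\|m(P)\|\le7m(P)\quad\text{for every $P\in A_d$ without zeros on $\T^d$}.
\end{equation}

\begin{lemma}\label{lem:height}
There is a constant $C$, depending only on $G$, with the following property. If $F\in A_d[G]$, $L\ge1$, and $\bigl|\log|F_\sigma|\bigr|\le L$ on $\T^d$ for all $\sigma$, then $\|I(F)\|\le CL$.
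\end{lemma}

\begin{proof}
We first find $h\in A_d[G]$ and $b\in A_d$, with $b$ zero-free on $\T^d$, such that the quotients $H_\sigma=h_\sigma/b$ satisfy
\[
|H_1|\ge3/2\ \text{ and }\ |H_\sigma|\le2/3\ \ (\sigma\ge2)\ \text{ on }\T^d,\qquad\|I(H_1)\|<\infty.
\]
For $d=0$, take $h=2G^N$ and $b=a_N$ with $N$ large, and use Lemma \ref{lem:const}.

For $d\ge1$, choose a rational $\lambda<1$ such that the torus $\T'$ given by $|x_1|=\lambda$, $|x_2|=\dots=|x_d|=1$ lies in $\mathcal A$. Choose an integer $\mu$ with $\lambda^\mu\le1/16$. For large $N$, put
\[
h=a_N-G^N+4x_1^\mu G^N,\qquad b=2a_N.
\]
On $\mathcal A$, the function $H_1$ is close to $2x_1^\mu$, and the other $H_\sigma$ are close to $1/2$. The measure of $\prod_\sigma(by-h_\sigma)$ is
\[
u:=I(H_1)+\nu m(b)\in\cC.
\]
On $\T'$ we have $|4H_1|<1<|4H_\sigma|$ for $\sigma\ge2$, and the mean of $\log|H_1|$ is $I(H_1)+\mu\log\lambda$. Replace $x_1$ by $\lambda x_1$ in $\prod_\sigma(4h_\sigma y-b)$, and clear denominators. By Jensen's formula and \eqref{lower}, we obtain $-I(H_1)+u'\in\cC$ with $u'\in W_{d-1}$. So $\|I(H_1)\|<\infty$ by \eqref{two}.

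In both cases $u=I(H_1)+\nu m(b)$ has $\|u\|<\infty$. With $p=\lceil3\nu L\rceil$, the polynomial $\prod_\sigma(b^py-F_\sigma h_\sigma^p)$ shows that $I(F)+pu\in\cC$. The same argument applies to $F_2\cdots F_\nu$, which also belongs to $A_d[G]$. It gives $m(F_1\cdots F_\nu)-I(F)+pu\in\cC$. The lemma follows from \eqref{two} and \eqref{seven}.
\end{proof}

\begin{lemma}\label{lem:main}
Let $a_N\in A_d$ be any sequence satisfying \eqref{flat}, with $N$ running through an infinite set. Then $\|NI(G)-m(a_N)\|=o(N)$.
\end{lemma}

\begin{proof}
Fix positive integers $D$ and $l$. We construct polynomials whose measures contain $NI(G)-m(a_N)$ with coefficient $\pm Dl$, while the denominator $a_N$ is paid for only about $l$ times.

\emph{Step 1: nested curves.} For an integer $B\ge100$, put
\[
z_0(w)=\frac{w-1}{B}\prod_{j=1}^{2D}\left(1-\frac{w}{B^{2j}}\right)^{2(-1)^j}.
\]
This function has degree $2D+1$. For $0\le i\le2D$, we have $z_0(B^{2i+1}w)\to w^{(-1)^i}$ as $B\to\infty$, locally uniformly on $\C^\times$. Fix $B$ large. Then $|z_0|<1/2$ on $|w|\le1$. For $|z|=1$, the equation $z_0(w)=z$ has exactly one root in each annulus $\tfrac12<|w|/B^{2i+1}<2$.

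Put $R=B^{4D+2}$. For a large integer $q$, define
\[
Z(s)=s^l\,z_0\bigl(q(s-1)\bigr).
\]
Apart from $0$ and $\infty$, the zeros and poles of $Z$ are the points $\alpha_j=1+B^{2j}/q$ for $0\le j\le2D$. Their orders are $n_0=1$ and $n_j=2(-1)^j$ for $j\ge1$. Fix $q$ large in terms of $R$ and $l$. By Rouch\'e's theorem, if $|z|=1$ then $Z(s)=z$ has $l$ roots with $|s|<1/4$, and one root $s_i(z)$ with $q(s_i-1)$ in the $i$th annulus. By degree there are no others.

The point $s_i(z)$ traces a Jordan curve $O_i$ with orientation $(-1)^i$. This curve encloses $\alpha_0,\dots,\alpha_i$, and no other zero or pole. Write $\int$ for the mean over $|z|=1$. For $u\notin O_i$ we have
\begin{equation}\label{oval}
(-1)^i\int\log|s_i(z)-u|=\sum_{j\le i}n_j\log|\alpha_j-u|-
\begin{cases}0&\text{if $u$ is outside $O_i$},\\ \log|Z(u)|&\text{if $u$ is inside $O_i$}.\end{cases}
\end{equation}
The first case is the residue theorem for $\log(s-u)\,\d Z/Z$. In the second case the singularities on the right cancel. Both sides are then harmonic in $u$, and they agree on $O_i$ by continuity, since $|Z|=1$ there.

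Write $Z=Z_1/Z_2$ with coprime $Z_1,Z_2\in\Z[s]$, and let $c$ be the leading coefficient of $Z_1$. Since $\deg Z_1>\deg Z_2$, we have $\prod_{Z(s)=z}(u-s)=(Z_1(u)-zZ_2(u))/c$. Thus there is a $c'\in\Q_{>0}$ such that
\begin{equation}\label{all}
\int\sum_{Z(s)=z}\log|s-u|=2\sum_{j\text{ odd}}\log|\alpha_j-u|+\log c'\qquad\text{if }|Z(u)|<1.
\end{equation}

Let $\mathcal D$ be either $\{1,3,\dots,2D-1\}$ or $\{2,4,\dots,2D\}$. On the set $|Z(s)|=1$, put $t(s)=R$ if $s\in O_i$ for some $i\in\mathcal D$, and $t(s)=1$ otherwise. This function is locally constant and invariant under conjugation. By Runge's theorem there are coprime $Y_1,Y_2\in\Z[s]$ such that $Y=Y_1/Y_2$ satisfies $|Y(s)-t(s)|<1/10$ on that set. None of the choices so far depends on $N$.

\emph{Step 2: the polynomial.} Let $N$ be large, and write
\[
a=a_N,\qquad r_\sigma=G_\sigma^N/a,\qquad P(x,u)=\prod_\sigma(au-G_\sigma^N)\in A_d[u].
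\]
If $d=0$, introduce a variable $x_1$ on which these quantities do not depend. Choose a positive integer $M$ that bounds the absolute values of the exponents of $x_1$ in $P$. Take it so large that the tori $|x_1|^M=t$, $|x_2|=\dots=|x_d|=1$ lie in $\mathcal A$ for $1/2\le t\le2R$. Denote the mean over such a torus by $\langle\cdot\rangle_t$. Put
\[
\chi=1-\frac{x_1^M}{2q},\qquad u_\sigma=\frac{r_\sigma}{\chi},
\]
and define
\begin{equation}\label{U}
U_t(s):=\bigl\langle\log|P(x,s\chi)|\bigr\rangle_t=\nu\bigl\langle\log|a\chi|\bigr\rangle_t+\Bigl\langle\sum_\sigma\log|s-u_\sigma|\Bigr\rangle_t.
\end{equation}
By \eqref{flat}, the $u_\sigma$ with $\sigma\ge2$ tend to $0$. So they are outside every $O_i$, and $|Z(u_\sigma)|<1$. Also $q(u_1-1)$ is close to $x_1^M/2$. This has two consequences.
\begin{itemize}
\item If $|x_1|^M$ is within $1/10$ of $1$, then $|q(u_1-1)|<2/3$. So $u_1$ is inside every $O_i$, and $|Z(u_1)|<1$.
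\item If $|x_1|^M$ is within $1/10$ of $R$, then $R/3<|q(u_1-1)|<R$. So $u_1$ is outside every $O_i$.
\end{itemize}
In both cases the distances from the $u_\sigma$ to the $\alpha_j$, and to the set $|Z|=1$, are bounded below independently of $N$.

The exponents of $x_1$ in $P(x,s\chi)$ have absolute value at most $(\nu+1)M$. Therefore
\[
S:=(Y_1Y_2)^{(\nu+1)M}\prod_{x_1^M=yY(s)}(2q)^\nu P(x,s\chi)
\]
is a polynomial in $s$ over $\Z[y^{\pm1},x_2^{\pm1},\dots,x_d^{\pm1}]$. Its degree is at most $\kappa M$, for an integer $\kappa$ independent of $N$. It follows that
\[
Q:=c^{\kappa M}\prod_{Z(s)=z}S
\]
is an integer Laurent polynomial in $y,x_2,\dots,x_d,z$. It has at most $n$ variables. By the position of the $u_\sigma$, it has no zeros on the unit torus. Hence $m(Q)/M\in\cC$.

\emph{Step 3: its measure.} Write $\equiv$ for equality up to a term on which $\|\cdot\|$ is bounded independently of $N$. By \eqref{lower} and \eqref{oval}, the numbers
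\[
\int\sum_{Z(s)=z}\log|Y_1(s)|,\qquad\int\sum_{Z(s)=z}\log|Y_2(s)|,\qquad\int\log|Y(s_i(z))|
\]
are fixed elements of $W_0$. By Lemma \ref{lem:const}, bounded rational multiples of fixed elements of $W_0$ are $\equiv0$.

Next, if $|Z(s)|=1$ then
\[
U_{|Y(s)|}(s)=U_{t(s)}(s)+\frac{\mu}{M}\log\frac{|Y(s)|}{t(s)},
\]
where $\mu$ is the winding number of $P(x,s\chi)$ in $x_1$. It is the winding number of $a^\nu$, increased by $M$ when $t(s)=R$. So $\mu$ depends on $s$ only through $t(s)$, and $|\mu|\le(\nu+1)M$. We conclude that
\[
\frac{m(Q)}M\equiv\int\sum_{Z(s)=z}U_1(s)+\sum_{i\in\mathcal D}\int\bigl(U_R(s_i(z))-U_1(s_i(z))\bigr).
\]
Insert \eqref{U}, and apply \eqref{oval} and \eqref{all}. Since $\sum_{j\le i}n_j=(-1)^i$, we obtain
\begin{equation}\label{measure}
\begin{split}
\frac{m(Q)}M\equiv{}&(l+1)\nu\,m(a)+2\sum_{j\text{ odd}}U_1(\alpha_j)\\
&+\sum_{i\in\mathcal D}(-1)^i\Bigl(\bigl\langle\log|Z(u_1)|\bigr\rangle_1+\sum_{j\le i}n_j\bigl(U_R(\alpha_j)-U_1(\alpha_j)\bigr)\Bigr).
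\end{split}
\end{equation}
The factorization of $Z$ gives
\begin{equation}\label{gain}
\bigl\langle\log|Z(u_1)|\bigr\rangle_1\equiv l\,I(r_1)+\sum_jn_jJ_j,\qquad J_j:=\bigl\langle\log|\alpha_j-u_1|\bigr\rangle_1.
\end{equation}

\emph{Step 4: estimates.} We claim that, for large $N$,
\begin{equation}\label{small}
\|m(a)\|,\quad\|J_j\|,\quad\|U_1(\alpha_j)\|,\quad\|U_R(\alpha_j)\|\ \le\ CN,
\end{equation}
with $C$ independent of $D$ and $l$. On $\mathcal A$ we have $\log|a|=N\log|G|+o(1)$, so the first bound follows from \eqref{seven}.

If $d\ge1$, the second bound follows from Lemma \ref{lem:height} applied to $F=2q^2(a\chi\alpha_j-G^N)$, because $F_\sigma=2q^2a\chi(\alpha_j-u_\sigma)$. The numbers $U_1(\alpha_j)$ and $U_R(\alpha_j)$ lie in $W_{d-1}$ by \eqref{lower}. They are therefore good, and \eqref{U} bounds their absolute values.

If $d=0$, Jensen's formula in $x_1$ gives
\[
J_j=\log|\alpha_j-r_1|,\qquad U_1(\alpha_j)=\log|P(\alpha_j)|,\qquad U_R(\alpha_j)=U_1(\alpha_j)-J_j+\log\frac{R\alpha_j}{2q}.
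\]
Now apply Lemma \ref{lem:height} to $q(a\alpha_j-G^N)$, and \eqref{seven} to the integer $q^\nu P(\alpha_j)$. This proves \eqref{small}.

Combine \eqref{measure}, \eqref{gain} and \eqref{small} for the two choices of $\mathcal D$. For large $N$ we find
\[
\pm Dl\,I(r_1)+E_\pm\in\cC,\qquad\|E_\pm\|\le\bigl((l+1)\nu C+C_D\bigr)N,
\]
where $C_D$ does not depend on $l$. Since $I(r_1)=NI(G)-m(a_N)$, it follows from \eqref{two} that
\[
\limsup_{N\to\infty}\frac{\|NI(G)-m(a_N)\|}{N}\le\frac{(l+1)\nu C+C_D}{Dl}.
\]
Let $l\to\infty$, and then $D\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nash}]
Let $b$ be a positive integer. Apply Lemma \ref{lem:main} with $d=0$, $G=b$, and powers $a_N$ of $2$ such that $b^N/a_N\to1$. We find that $\log b$ is good, so every element of $W_{-1}$ is good.

Now let $0\le d\le n-1$, and suppose that every element of $W_{d-1}$ is good. Let $G$ be dominant on $\T^d$, and let $a_N$ be the trace of $G^N$. For large $N$ the numbers $m(a_N)/N$ lie in $W_{d-1}$. By Lemma \ref{lem:main} they converge to $I(G)$ for $\|\cdot\|$, so $I(G)$ is good. By Lemma \ref{lem:dom}, every element of $W_d$ is good. By induction, every positive element of $W_{n-1}$ lies in $\cC$. Multiplication by a monomial turns the resulting Laurent polynomial into a polynomial.
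\end{proof}

\section{Speculation and Conclusion}

Theorem \ref{thm:nash} and \eqref{lower} give a subtraction rule. Suppose that $n\ge2$, that $P$ and $Q$ are polynomials over $\Qb$ without zeros on $\T^n$, and that $m(P)>m(Q)$. Then a positive integer multiple of $m(P)-m(Q)$ is the measure of an integer polynomial in the same $n$ variables. The rule fails for $n=1$, since no positive power of $3/2$ is an algebraic integer.

Two questions remain open. First, our polynomials are large products of resultants, and we have no useful bound for their degrees or for $N$. Rogers also hoped that the polynomial for $L(\Delta,12)$ would define a model of a variety attached to $\Delta$. We have not shown that it can be chosen in this way, or even that it can be chosen irreducible.

Second, for $k>12$ we use $2k-12$ variables. The class of Deninger and Scholl for $L(\Delta,k)$ has motivic weight $k$, which suggests that $k$ variables may suffice if $P$ is allowed to vanish on the torus. The two counts agree at $k=12$. Our method does not reach the smaller count for larger $k$, because Lemma \ref{lem:main} needs one root that stays separated from all the others.

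\end{document}
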